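# Pointwise theory for trend filtering of every order, and a solution of the gap problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nonasymptotic elementwise error bound for trend filtering of every order, for arbitrary signals and general convex losses. For squared loss it gives the exact order of the worst-case pointwise risk over Hölder classes as a function of the tuning parameter. We then find the pointwise limit distribution of trend filtering in the undersmoothed, critical and oversmoothed regimes. The same method solves the gap problem of Balabdaoui and Wellner. This gives unconditional pointwise rates and limit laws for the maximum likelihood and least squares estimators of a k-monotone density, and for higher-order convex regression.

## 1. Introduction

We observe $y_j=\theta^*_j+\varepsilon_j$ for $j\in[n]$. Let $(\Delta\theta)_j=\theta_{j+1}-\theta_j$ and $D=\Delta^r$, with $n>r$. Trend filtering with convex loss $\rho$ and tuning parameter $\lambda>0$ is

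$$\hat\theta\in\arg\min_{\theta\in\mathbb R^n}\ \sum_j\rho(y_j-\theta_j)+\lambda\|D\theta\|_1. \tag{1}$$

Its *knots* are the indices $j$ with $(D\hat\theta)_j\ne0$. The case $r=1$ is the fused lasso.

**Known results on trend filtering.** For general $r$, the existing theory bounds global losses such as mean squared error [1–5]. Zhang and Chatterjee [6] proved elementwise bounds for $r=1$ and piecewise constant signals, and asked about higher orders.

Chatterjee [7] treated arbitrary signals for $r=1$ through a min–max formula. For higher orders he introduced a different estimator, noting that a local analysis of (1) seems difficult without such a formula. Recent pointwise results for quantile loss and for graphs [8–10] also concern first-order penalties.

**Known results on shape constraints.** Groeneboom, Jongbloed and Wellner [11] obtained the pointwise limit theory for convex regression and convex densities. For $k$-monotone densities with $k\ge3$, the obstacle is the *gap problem*: to show that the knots near a fixed point are $O_P(n^{-1/(2k+1)})$ apart. Mammen and van de Geer [1, p. 400] conjectured the same spacing for the continuous version of (1).

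Balabdaoui and Wellner [12] derived the gap bound and the limit theory from a conjecture on Hermite interpolation. Balabdaoui, Foucart and Wellner [14] disproved that conjecture, leaving the gap bound and the pointwise rate open. The global Hellinger rate is known [15].

**New results.** For every $r\ge2$ we prove:

1. An elementwise bound for (1), with matching lower bounds for squared loss (Theorem 1, Corollary 2).
2. The pointwise limit law and the knot spacing of trend filtering (Theorems 3 and 4).
3. The gap conjecture and the pointwise limit law for $r$-monotone densities and $r$-convex regression (Theorem 5). For $r=2$ this recovers [11].

We use local energy estimates in place of min–max formulas and spline interpolation. Cutoff inequalities, absorption, and iteration of a smallness condition across scales are classical in elliptic regularity [16]. Weighted energy methods for higher-order equations go back to Bernis [17].

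## 2. Results

Fix $r\ge2$. Constants $c,C>0$ depend only on $r$ and on parameters indicated in the statements. Squared loss means $\rho(x)=x^2/2$.

### 2.1 Elementwise bounds

Let $I(i,h)=\{j\in[n]:|j-i|\le h\}$. Define the local approximation error

$$\beta_i(H)=\min_{\deg p<r}\ \max_{j\in I(i,H)}|\theta_j^*-p(j)|.$$

Let $\psi$ be the right derivative of $\rho$, and put $L_j(a)=\mathbb E\psi(\varepsilon_j-a)$.

**Assumption A.** The errors are independent, and each $\psi(\varepsilon_j-a)-L_j(a)$ is sub-Gaussian with parameter $\sigma$. For some $\kappa\ge1$ and $T\in(0,\infty]$,

$$L_j(0)=0,\qquad a^2/\kappa\le-aL_j(a)\le\kappa a^2\quad\text{for }|a|\le T.$$

For squared loss and centered sub-Gaussian errors, this holds with $\kappa=1$ and $T=\infty$. For quantile loss it holds with $\sigma=1/2$, provided the errors have the target quantile at $0$ and densities between $1/\kappa$ and $\kappa$ on $[-T,T]$.

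**Theorem 1.** *Suppose Assumption A holds. For any $\theta^*$, $i\in[n]$, $0<H\le n$ and $t\ge1$, put*

$$B=\beta_i(H)+\frac{\lambda}{H^r}+\frac{(\sigma^2t)^{r/(2r-1)}}{\lambda^{1/(2r-1)}}.$$

*If $B\le cT$, then with probability at least $1-9e^{-t}$ every solution of (1) satisfies*

$$|\hat\theta_i-\theta_i^*|\le CB+Ce^{-c(T/B)^{1/r}}\|\hat\theta-\theta^*\|_\infty. \tag{2}$$

*The constants depend only on $r,\kappa$. If $T=\infty$, in particular for squared loss, the last term is absent.*

The theorem includes boundary points. If $\theta^*$ is a polynomial of degree less than $r$ on $I(i,H)$, then $\lambda=\sigma H^{r-1/2}$ gives $B\asymp\sigma/\sqrt H$ for fixed $t$, the parametric rate.

For the $\tau$-quantile loss, comparison with $\theta=0$ gives $\min(\tau,1-\tau)\|y-\hat\theta\|_1\le\|y\|_1$. So if $y$ and $\theta^*$ are polynomially bounded in $n$, the last term of (2) is negligible once $B=o((\log n)^{-r})$. This covers Cauchy errors.

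For $0<s\le r$ and $m=\lceil s\rceil-1$, let $\mathcal H^s$ be the class of functions on $[0,1]$ with $|f^{(m)}(x)-f^{(m)}(x')|\le|x-x'|^{s-m}$.

**Corollary 2.** *Take squared loss, independent $N(0,1)$ errors and $n$ large. In (a) and (b), $\theta_j^*=f(j/n)$ and constants may depend on $s$.*

*(a) Uniformly over $1\le\lambda\le n^{r-1/2}$,*

$$\sup_{f\in\mathcal H^s}\max_i\mathbb E|\hat\theta_i-\theta_i^*|\asymp(\lambda/n^r)^{s/(s+r)}+\lambda^{-1/(2r-1)}.$$

*In particular, $\lambda=n^{s(2r-1)/(2s+1)}$ attains the minimax rate $n^{-s/(2s+1)}$, with no logarithmic loss.*

*(b) For a suitable $\lambda$ and every $f\in\mathcal H^s$, with probability $1-O(1/n)$,*

$$\|\hat\theta-\theta^*\|_\infty\le C(\log n/n)^{s/(2s+1)}.$$

*(c) There are data-driven values $\hat\lambda_i$ such that, for every $\theta^*$, with probability $1-O(1/n)$,*

$$|\hat\theta_i(\hat\lambda_i)-\theta_i^*|\le C\inf_{0<H\le n}\Big\{\beta_i(H)+\sqrt{(\log n)/H}\Big\}\quad\text{for all }i.$$

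### 2.2 Limit distributions

Given a continuous function $W$ on $\mathbb R$ and $a\in\mathbb R$, consider continuous functions $Z,U$ such that $\mu=Z^{(r)}+a\,dx$ is a locally finite signed measure and

$$(-1)^rU^{(r)}=W'-Z,\qquad U(x)=O(1+|x|). \tag{3}$$

Derivatives are distributional. We define two problems by adding constraints:

- Problem $P_a$: $\ |U|\le1$ and $U\mu=|\mu|$.
- Problem $P_\infty$: $\ a=1$, $U\le0$, $\mu\ge0$ and $U\mu=0$.

**Theorem 3.** *Let $W$ be two-sided standard Brownian motion. Each problem almost surely has a unique solution, and the solution is stationary. The derivatives $Z^{(j)}(0)$, $0\le j<r$, exist almost surely and are nondegenerate.*

Write $\mathbf Z_a$ or $\mathbf Z_\infty$ for this vector of derivatives.

We say that *the knots are at scale $h$* near a point if, for each fixed $m$, the distance to the $m$th knot on either side, divided by $h$, is bounded away from $0$ and $\infty$ in probability.

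In the regression results below, the errors are i.i.d. with mean zero and variance $\sigma^2\in(0,\infty)$. The signal is $\theta_j^*=f(j/n)$, where $f$ is $C^r$ near $x_0\in(0,1)$. Put $i=\lfloor nx_0\rfloor$ and

$$d_0=f^{(r)}(x_0),\qquad \lambda_*=n^{r(2r-1)/(2r+1)},\qquad V_n(h)=\Big(\sigma^{-1}h^{j+1/2}\Delta^j(\hat\theta-\theta^*)_i\Big)_{0\le j<r}.$$

**Theorem 4.** *Let $\hat\theta$ be trend filtering with squared loss.*

*(a) Suppose $\lambda\to\infty$ and $\lambda/\lambda_*\to\ell\in[0,\infty)$. Then $V_n(h)\Rightarrow\mathbf Z_a$, where*

$$h=(\lambda/\sigma)^{2/(2r-1)},\qquad a=(d_0/\sigma)(\ell/\sigma)^{(2r+1)/(2r-1)}.$$

*(b) Suppose $d_0>0$, $\lambda/\lambda_*\to\infty$ and $\lambda=o(n^r)$. Then $V_n(h)\Rightarrow\mathbf Z_\infty$, where $h=(\sigma n^r/d_0)^{2/(2r+1)}$.*

*In both cases the knots near $i$ are at scale $h$.*

The case $d_0<0$ of (b) follows by changing signs. Thus, wherever $f^{(r)}\neq0$, trend filtering keeps the rate $n^{-r/(2r+1)}$ throughout the range $\lambda_*\lesssim\lambda\ll n^r$. Its knot spacing on $[0,1]$ is then $n^{-1/(2r+1)}$, which is the Mammen–van de Geer conjecture for the discrete estimator.

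When $\ell=0$, the limit in (a) depends only on $r$. The confidence interval $\hat\theta_i\pm z\sigma(\sigma/\lambda)^{1/(2r-1)}$ then has asymptotic coverage $\mathbb P(|Z_0(0)|\le z)$ at every continuity point $z$.

A density $g_0$ on $(0,\infty)$ is *$r$-monotone* if $(-1)^jg_0^{(j)}$ is nonnegative, nonincreasing and convex for $0\le j\le r-2$. Let $\mathbb G_n$ be the empirical distribution of an i.i.d. sample from $g_0$. The MLE maximizes $\int\log g\,d\mathbb G_n$ over $r$-monotone densities. The LSE minimizes $\frac12\int g^2-\int g\,d\mathbb G_n$ over square-integrable $r$-monotone functions.

**Theorem 5.** *(a) Suppose $f\in C^r[0,1]$, $f^{(r)}\ge0$ and $d_0>0$. The least squares estimator under the constraint $D\theta\ge0$ satisfies the conclusions of Theorem 4(b), including the knot spacing.*

*(b) Suppose $g_0$ is $r$-monotone and $C^r$ near $x_0>0$, with $d_0:=(-1)^rg_0^{(r)}(x_0)>0$. Let $\hat g$ be the MLE, or the LSE if $g_0$ is bounded. Put $h=(g_0(x_0)/(nd_0^2))^{1/(2r+1)}$. Then*

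$$\left(\frac{(-1)^j\big(\hat g^{(j)}(x_0)-g_0^{(j)}(x_0)\big)}{d_0h^{r-j}}\right)_{0\le j<r}\Rightarrow\mathbf Z_\infty,$$

*and the knots of $\hat g$ near $x_0$ are at scale $h$.*

These rates match the minimax lower bounds of [13].

Our regression results assume equally spaced design, and the regression limit laws concern squared loss. We do not prove a higher-order analogue of the finer bound in [6] immediately next to a change point.

## 3. Two elementary lemmas

We treat discrete and continuous problems together, using a *mesh* $\delta\ge0$.

- If $\delta>0$, functions live on $\delta\mathbb Z$, $\partial$ is the forward difference quotient, and $\int=\delta\sum$. Norms on an interval $J$ use only differences whose points lie in $J$, and $|J|=\int_J1$.
- If $\delta=0$, then $\partial$ is the derivative, $\partial^re$ may be a measure, and its $L^1$ norm means total variation.

**Lemma 6.** *For $0\le k<r$, $0<\ell\le|J|$ and $p\in\{1,2\}$,*

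$$\|\partial^ke\|_{\infty,J}\le C\big(|J|^{-k-1}\|e\|_{1,J}+|J|^{r-k-1}\|\partial^re\|_{1,J}\big), \tag{4}$$

$$\|\partial^ke\|_{p,J}\le C\big(\ell^{-k}\|e\|_{p,J}+\ell^{r-k}\|\partial^re\|_{p,J}\big). \tag{5}$$

*If $\partial^re\ge-b$ on $[x-2\ell,x+2\ell]$, where $b\ge0$ and $\ell\ge4r\delta$, then*

$$\|\partial^re\|_{1,[x-\ell,x+\ell]}\le C\big(b\ell+\ell^{-r}\|e\|_{1,[x-2\ell,x+2\ell]}\big). \tag{6}$$

*Proof.* If $J$ has at most $r$ mesh points, (4) is trivial. Otherwise let $P$ be the Newton or Taylor polynomial of $e$ of degree $r-1$ at the left endpoint. Repeated summation gives

$$\|\partial^k(e-P)\|_\infty\le|J|^{r-k-1}\|\partial^re\|_1.$$

Equivalence of norms on polynomials gives $\|\partial^kP\|_\infty\le C|J|^{-k-1}\|P\|_1$. The constant is uniform in the mesh, by convergence of Riemann sums. This proves (4).

If $\ell\le4r\delta$, (5) is trivial. Otherwise apply (4) and Hölder's inequality on a cover of $J$ by intervals of length comparable to $\ell$, with bounded overlap, such that each difference lies in one of them.

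For (6), integrate $\partial^re+b\ge0$ against a smooth cutoff and move the derivatives onto the cutoff. ∎

**Lemma 7 (absorption).** *Let $k\ge1$ and let $Q\ge0$ be bounded on $[\ell/2,\ell]$. If $Q(s)\le2^{-k-1}Q(s')+K(s'-s)^{-k}$ for all $s<s'$ in this interval, then $Q(\ell/2)\le2\cdot4^kK\ell^{-k}$.*

*Proof.* Iterate along $s_j=\ell-2^{-j-1}\ell$ and sum the geometric series. ∎

We also use the Leibniz formula

$$\partial^r(\eta e)(x)=\eta(x)\partial^re(x)+\sum_{k<r}\binom rk\partial^{r-k}\eta(x)\,\partial^ke(x+(r-k)\delta). \tag{7}$$

## 4. Proof of the elementwise bounds

In this section $\delta=1$. Note that $|I(i,h)|\ge h$ for $0<h\le n$, and $|I(i,h)|\le3h$ for $h\ge1$. Define

$$N(\xi;I)=\max_{J\subset I\text{ an interval}}\Big|\sum_{j\in J}\xi_j\Big|.$$

The optimality conditions for (1) give vectors $g,u$ with

$$g_j\text{ a subgradient of }\rho\text{ at }y_j-\hat\theta_j,\quad g=D^\top u,\quad |u_j|\le\lambda,\quad u_j(D\hat\theta)_j=\lambda|(D\hat\theta)_j|. \tag{8}$$

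In particular $|g_j|\le2^r\lambda$.

Fix a polynomial $p$ of degree less than $r$. Set $e=\hat\theta-p$, $z=y-p$ and $\xi_j=\psi(z_j)$. Then $De=D\hat\theta$, and convexity gives $e_j(\xi_j-g_j)\ge0$.

**Lemma 8 (local energy).** *Let $1\le\ell\le n$. Suppose $|e|\le M$ on $I(x,\ell)$ and $N(\xi;I(x,\ell))\le A\lambda\ell^{1-r}$. Then*

$$\lambda^{-1}\sum_{j\in I(x,\ell/2)}e_j(\xi_j-g_j)+\|De\|_{1,I(x,\ell/2)}\le C_AM\ell^{1-r}. \tag{9}$$

*Proof.* Let $Q(s)$ be the left side with $s$ in place of $\ell/2$. Take $\ell/2\le s<s'\le\ell$, and put $d=s'-s$ and $I'=I(x,s')$. By Lemma 7 it suffices to prove

$$Q(s)\le2^{-r-1}Q(s')+C_AM\ell d^{-r}. \tag{10}$$

If $d\le4r$, this follows from the trivial bound $Q(s)\le C_AM\ell$.

Otherwise choose a cutoff $0\le\eta\le1$ that equals $1$ for $|j-x|\le s$, vanishes for $|j-x|\ge s+d/2$, and has $|\Delta^k\eta|\le Cd^{-k}$ for $k\le r$. By (7) and (8),

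$$\langle g,\eta e\rangle=\langle u,D(\eta e)\rangle\ge\lambda\sum_j\eta_j|(De)_j|-C\lambda\sum_{k<r}d^{k-r}\|\Delta^ke\|_{1,I'}.$$

Summation by parts gives

$$|\langle\xi,\eta e\rangle|\le CA\lambda\ell^{1-r}\big(M+\|\Delta e\|_{1,I'}\big).$$

Since $r\ge2$ and $d\le\ell$, these two inequalities yield

$$Q(s)\le C_A\Big(M\ell^{1-r}+\sum_{k<r}d^{k-r}\|\Delta^ke\|_{1,I'}\Big).$$

Apply (5) with length $\vartheta d$, where $0<\vartheta<1$. The right side is at most $C_A\vartheta Q(s')+C_{A,\vartheta}M\ell d^{-r}$. A small $\vartheta$ gives (10). ∎

**Proposition 9.** *Let $0<h\le n$, $B=\lambda h^{-r}$, $I=I(i,h)$ and $A\ge1$. Suppose $N(\xi;I)\le AB|I|$. Suppose also that for both signs, all intervals $J\subset I$, and all integers $k\ge0$ with $2^kB\le T$,*

$$\mp\sum_{j\in J}\psi(z_j\mp2^kB)\ge2^kB|J|/A-AB|I|\sqrt{k+1}. \tag{11}$$

*If $T\ge C_AB$, then*

$$|e_i|\le C_AB+2\exp\big(-c_A(T/B)^{1/r}\big)\|e\|_{\infty,I}.$$

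*Proof.* Put $\ell_k=K2^{-k/r}h$, where $K$ is a large constant. We show that a large error forces an error twice as large nearby.

*Claim.* Suppose $2^kB\le T$, $\ell_k\le h$, $I(x,\ell_k)\subset I$ and $|e_x|\ge2^{k+2}B$. Then $|e_{x'}|>2|e_x|$ for some $x'\in I(x,\ell_k)$.

Suppose not. Write $\ell=\ell_k$, and by symmetry take $e_x>0$. We first find an interval $J\subset I$ with

$$|J|\ge c_A\ell,\qquad e\ge e_x/2\text{ on }J,\qquad\Big|\sum_Jg_j\Big|\le C_A\lambda\ell^{1-r}. \tag{12}$$

If $\ell<1$, take $J=\{x\}$.

If $\ell\ge1$, then $N(\xi;I)\le3A\lambda\ell^{1-r}$, so Lemma 8 applies with $M=2e_x$. By (4) and (9), $|\Delta e|\le C_Ae_x/\ell$ on $I(x,\ell/2)$. Hence $e\ge e_x/2$ on $J=I(x,c_A\ell)$. The first term of (9) now gives $\sum_J|\xi_j-g_j|\le C_A\lambda\ell^{1-r}$, and (12) follows.

On $J$ we have $e_j>2^kB$, so $g_j\le\psi(z_j-2^kB)$. Combine (11) and (12), and divide by $B|J|$. Since $|I|/|J|\le C_Ah/\ell$, we get

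$$2^k\le C_A\Big(\frac h\ell\sqrt{k+1}+\frac{h^r}{\ell^r}\Big)=C_A\Big(\frac{2^{k/r}\sqrt{k+1}}K+\frac{2^k}{K^r}\Big).$$

Here $C_A$ does not depend on $K$, and $2^{k/r}\sqrt{k+1}\le2^k$. For large $K$ this is a contradiction, which proves the claim.

Fix such a $K$, and choose $k_0=k_0(r,A)$ with $\sum_{k\ge k_0}\ell_k\le h/2$. We may assume $T\ge2^{k_0}B$ and $|e_i|\ge2^{k_0+2}B$. Starting at $i$, apply the claim successively with $k=k_0,k_0+1,\dots$. The resulting points stay in $I(i,h/2)$.

If $T=\infty$, the process never stops. This is impossible, since $I$ is finite.

If $T<\infty$, let $k_1$ be the largest admissible $k$. After reaching it, apply the claim $\lfloor h/(2\ell_{k_1})\rfloor$ more times with $k=k_1$. The points stay in $I$, so

$$\|e\|_{\infty,I}\ge2^{\lfloor h/(2\ell_{k_1})\rfloor}|e_i|.$$

Finally, $h/\ell_{k_1}\ge(T/2B)^{1/r}/K$. ∎

For squared loss, (11) with $T=\infty$ follows from the first hypothesis. We obtain a deterministic statement that involves no data outside the window:

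$$N(y-p;I(i,h))\le A\lambda h^{1-r}\quad\Longrightarrow\quad|\hat\theta_i-p(i)|\le C_A\lambda h^{-r}. \tag{13}$$

**Proof of Theorem 1.** Let $p$ attain $\beta_i(H)$, and put $h=(\lambda/B)^{1/r}\le H$ and $I=I(i,h)$. The definition of $B$ gives $|\theta^*-p|\le B$ on $I$, and

$$\sigma\sqrt t\le B\sqrt h\le B\sqrt{|I|}.$$

For a fixed $a$, apply the sub-Gaussian maximal inequality to the centered variables $\psi(z_j-a)-\mathbb E\psi(z_j-a)$. With probability at least $1-2e^{-t-k}$, all their interval sums in $I$ are bounded in absolute value by

$$2\sigma\sqrt{2|I|(t+k)}\le3B|I|\sqrt{k+1}.$$

Use this for $a=0$ with $k=0$, and for $a=\pm2^kB$ with each $k\ge0$. The total failure probability is below $9e^{-t}$.

Assumption A gives $|\mathbb E\psi(z_j)|\le\kappa B$. When $2^kB\le T/2$, it also gives

$$\mp\mathbb E\psi(z_j\mp2^kB)\ge(2^k-1)B/\kappa.$$

Thus Proposition 9 applies with $A=\kappa+4$ and $T/2$ in place of $T$. Since $e$ and $\hat\theta-\theta^*$ differ by at most $B$ on $I$, (2) follows. ∎

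**Proof of Corollary 2.** Taylor's theorem gives $\beta_i(H)\le C(H/n)^s$. For the upper bound in (a), take $H=(\lambda n^s)^{1/(s+r)}$ and integrate the tail bound.

For the lower bounds, fix a smooth $0\le\varphi\le1$ supported in $[-1,1]$, with $\varphi(0)=1$.

First take $f=0$ and $m=\lceil K\lambda^{2/(2r-1)}\rceil$. If $m\le n$, put $\varphi_j=\varphi((j-1)/m)$. By (8), $|\langle\varepsilon-\hat\theta,\varphi\rangle|\le C\lambda m^{1-r}$, whereas $\mathbb E|\langle\varepsilon,\varphi\rangle|\ge c\sqrt m$. For large $K$ this gives

$$\max_i\mathbb E|\hat\theta_i|\ge c/\sqrt m\asymp\lambda^{-1/(2r-1)}.$$

If $m>n$, testing with the constant vector gives the same bound.

Next take $\theta_j^*=b\,\varphi((j-i)/w)$ with $b=c_0(w/n)^s$. For small $c_0$ this comes from a function in $\mathcal H^s$. With a new large constant $K$, put $h=Kw$ and choose $w$ so that $bwh^{r-1}=\lambda$. Then $w\ge1$ for large $n$, and $b\asymp(\lambda/n^r)^{s/(s+r)}$. There are two cases.

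- If $h^{r-1/2}>\lambda$, then $b=K\lambda h^{-r}\le K\lambda^{-1/(2r-1)}$, so the first lower bound suffices.
- Otherwise $h\le n$, and $N(y;I(i,h))\le3bw+C\sqrt h\le C\lambda h^{1-r}$ with probability at least $1/2$. On that event (13) gives $|\hat\theta_i|\le Cb/K\le b/2$. The risk is therefore at least $b/4$.

For (b) and (c), put $t=3\log n$, and let $\hat\theta^H$ be the fit with $\lambda=\sqrt t\,H^{r-1/2}$. With probability $1-O(1/n)$, Theorem 1 gives

$$|\hat\theta_i^H-\theta_i^*|\le C_0\big(\beta_i(H)+\sqrt{t/H}\big)$$

for all $i$ and all powers of two $H\in[1/2,n]$. Taking $H\asymp n(\log n/n)^{1/(2s+1)}$ proves (b).

For (c), use Lepski's rule [18]. Select the largest grid value $H$ such that $|\hat\theta_i^H-\hat\theta_i^{H'}|\le4C_0\sqrt{t/H'}$ for all grid values $H'\le H$. Let $H_*$ be the largest grid value with $\beta_i(H_*)\le\sqrt{t/H_*}$. The selected value is at least $H_*$, so the error is at most $6C_0\sqrt{t/H_*}$. Since $\beta_i$ is nondecreasing, this is at most a constant times the infimum in (c). ∎

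## 5. Descent through scales

This section contains the main estimate behind the gap problem.

A *local system* of mesh $\delta$ on an interval consists of functions $e,u$ and data $W,q,w$ such that

$$\int u\,\partial^r\varphi=\int\varphi\,dW-\int we\varphi \tag{14}$$

for all test functions supported more than $r\delta$ from the endpoints. Here $\int\varphi\,dW$ means $-\int W\partial\varphi$.

When $\delta=0$, we require $u$ to be continuous and $W$ locally bounded. By mollification, (14) then holds also when $\partial^r\varphi$ is a measure.

Put $\mu=\partial^re+q$. The system is

- *two-sided* if $|u|\le1$ and $u\mu=|\mu|$;
- *one-sided* if $u\le0$, $\mu\ge0$, $u\mu=0$ and $1/2\le q,w\le2$.

In applications, $e$ is the rescaled error, while $q$ and $\mu$ are the $r$th derivatives of the truth and of the fit.

**Lemma 10 (small errors improve).** *Consider a one-sided system on $[-4,4]$. Put $\alpha=\int_{-4}^4e^2$, and let $\nu$ be the oscillation of $W$ on $[-4,4]$. There is $\epsilon_0=\epsilon_0(r)>0$ such that $\alpha+\delta\le\epsilon_0$ implies*

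$$\int_{-1}^1e^2\le C(\alpha^2+\delta+\nu), \tag{15}$$

$$\|e\|_{\infty,[-1,1]}+\|\partial^re\|_{1,[-1,1]}+\|u\|_{\infty,[-1,1]}\le C(1+\nu). \tag{16}$$

*Proof.* **Step 1: the lower derivatives are small.** Put $\omega=\alpha^{1/(2r+1)}+4r\delta$. By Cauchy–Schwarz, the $L^1$ norm of $e$ on any interval of length $4\omega$ is at most $C\omega^{r+1}$. Since $\partial^re\ge-2$, (6) and (4) with $\ell=\omega$ give

$$|\partial^ke|\le C\omega^{r-k}\le C\omega\quad\text{on }[-7/2,7/2],\qquad k<r. \tag{17}$$

Applying (6) with $\ell=1$ also gives $\|\partial^re\|_{1,[-1,1]}\le C$.

**Step 2: a test function.** Fix a smooth $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $m=2r(2r+1)$ and $\eta=\zeta^m$. Write

$$\partial^r(\eta e)=\eta\,\partial^re+\Gamma.$$

Then $\Gamma$ vanishes outside $E=[-2-r\delta,2]$. On $E$, (7), (17) and Young's inequality give

$$|\Gamma|\le C\omega(\zeta^{m-r}+\delta)\le\eta/4+C(\omega^{m/r}+\delta)\le\eta/4+b,\qquad b:=C_1(\alpha^2+\delta).$$

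Fix a smooth $\chi$, compactly supported in $(-3,3)$, such that

$$\chi^{(r)}\ge0\ \text{ outside }[-\tfrac12,\tfrac12],\qquad\chi^{(r)}\ge1\ \text{ for }\tfrac34\le|x|\le\tfrac94.$$

To construct it, start with a nonnegative bump that is at least $1$ on the latter set. Subtract a smooth function supported in $[-1/2,1/2]$ with the same moments of orders $0,\dots,r-1$. Then integrate $r$ times.

Set $\varphi=\eta e-b\chi$. Then

$$\partial^r\varphi=\eta\mu-(\eta q-\Gamma+b\,\partial^r\chi).$$

For small $\epsilon_0$, the expression in parentheses is nonnegative everywhere. To see this, note that $\partial^r\chi(x)$ is an average of $\chi^{(r)}$ over $[x,x+r\delta]$.

- On $[-1,1]$, the expression is at least $1/4-Cb\ge0$.
- On the rest of $E$, we have $\partial^r\chi\ge1$, so it is at least $\eta/4$.
- Outside $E$, it equals $b\,\partial^r\chi\ge0$.

Since $u\le0$ and $u\mu=0$, it follows that $\int u\,\partial^r\varphi\ge0$. Equations (14) and (17) now give

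$$\tfrac12\int_{-1}^1e^2-Cb\le\int we\varphi\le\int\varphi\,dW\le\nu\|\partial\varphi\|_1\le C\nu.$$

This proves (15).

**Step 3: the bound on $u$.** Divide $[-1,1]$ into $2r$ equal intervals. By (17) with $k=r-1$, each has $\mu$-mass at least $1/(2r)-C\omega>0$. Each therefore contains a zero of $u$. Taking alternate intervals gives $r$ zeros separated by at least $1/r$.

Integrating (14) $r$ times shows that, on $[-1,1]$, $u$ is within $C(1+\nu)$ of a polynomial of degree less than $r$. Lagrange interpolation at the zeros bounds that polynomial by $C(1+\nu)$. This proves (16). ∎

Put $\gamma=(r+1)/(2r)$, so that $1/2<\gamma<1$.

**Lemma 11.** *There is $\epsilon_1=\epsilon_1(r)>0$ with the following property. Suppose a one-sided system on $[-5L,5L]$ has $\delta\le1$ and*

$$\int_{-5L}^{5L}e^2\le\epsilon_1L^{2r+1},\qquad|W(x)|\le A(1+|x|)^\gamma.$$

*If $L\ge L_0(A)$, then at every mesh point $|x|\le L$,*

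$$|u(x)|+|e(x)|+\|\partial^re\|_{1,[x-1,x+1]}\le C_A(1+|x|).$$

*Proof.* For $R\le L$, the functions

$$R^{-r}e(x+R\,\cdot),\qquad R^{-2r}u(x+R\,\cdot),\qquad R^{-r-1}W(x+R\,\cdot)$$

form a one-sided system on $[-4,4]$ with mesh $\delta/R$. Its parameters in Lemma 10 satisfy

$$\alpha(R)=R^{-2r-1}\int_{x-4R}^{x+4R}e^2,\qquad\nu(R)\le2A(1+|x|+4R)^\gamma R^{-r-1}.$$

Whenever that lemma applies, it gives

$$\alpha(R/4)\le C_2\big(\alpha(R)^2+\delta/R+\nu(R)\big),$$

with $C_2\ge1$. Set $\epsilon_1=\min(\epsilon_0/2,1/(2C_2))$. For a large constant $K_A\ge1$,

$$R\ge R_x:=K_A(1+|x|)^{1/(2r)}\quad\Longrightarrow\quad\delta/R+\nu(R)\le\epsilon_1/(2C_2).$$

At these scales, $\alpha(R)\le\epsilon_1$ implies $\alpha(R/4)\le\epsilon_1$.

For large $L$ we have $L\ge R_x$, and $\alpha(L)\le\epsilon_1$ by assumption. Descend from $L$ to a scale $R\in[R_x,4R_x)$ and apply (16). The three quantities in the statement are at most $CR^{2r}$, $CR^r$ and $CR$, respectively. ∎

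## 6. The limit problems

**Lemma 12.** *In each of $P_a$ and $P_\infty$, the function $W$ determines at most one $Z$. It also determines $U$ if $\mu$ has infinite support.*

*Proof.* Given two solutions, put $V=U_1-U_2$. Then $(-1)^rV^{(r)}=Z_2-Z_1$, so $V\in C^r$. The constraints imply $V(\mu_1-\mu_2)\ge0$. For any smooth compactly supported $\eta\ge0$, integration by parts gives

$$\int(\eta V)^{(r)}V^{(r)}=-\int\eta V\,d(\mu_1-\mu_2)\le0.$$

Let $Q(s)=\int_{-s}^s(V^{(r)})^2$. For $R/2\le s<s'\le R$ and $d=s'-s$, a cutoff between $[-s,s]$ and $[-s',s']$ yields

$$Q(s)\le C\,Q(s')^{1/2}\sum_{k<r}d^{k-r}\|V^{(k)}\|_{2,[-s',s']}\le2^{-2r-1}Q(s')+Cd^{-2r}\int_{-R}^RV^2.$$

The last step uses (5), with length a small multiple of $d$, and Young's inequality.

Since $V=O(1+|x|)$, Lemma 7 gives $Q(R/2)=O(R^{3-2r})\to0$. Hence $Z_1=Z_2$. Finally, $V$ is a polynomial that vanishes on the support of $\mu$. ∎

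**Lemma 13.** *Consider local systems of one type on intervals exhausting $\mathbb R$, with $\delta_n\to0$. Suppose that:*

1. *locally uniformly, $W_n\to W$ with $W$ continuous, $q_n\to a$ and $w_n\to1$, where $a=1$ in the one-sided case;*
2. *$\|e_n\|_\infty+\|\partial^re_n\|_1$ is bounded on each compact interval;*
3. *$\limsup_n\sup_{|x|\le R}|u_n(x)|=O(1+R)$.*

*Then every subsequence has a further subsequence along which $(e_n,u_n)$ converges locally uniformly to a solution of the corresponding limit problem, and $\mu_n\to\mu$ vaguely.*

*Proof.* Interpolate mesh functions linearly. By (4), the $e_n$ are locally uniformly Lipschitz, so a subsequence converges locally uniformly to some $Z$. The measures $\mu_n$ have locally bounded variation, so they converge vaguely to $\mu=Z^{(r)}+a\,dx$.

By (14), $u_n$ is a polynomial of degree less than $r$ plus an $r$-fold integral of $\pm(dW_n-w_ne_n)$. The integrals converge locally uniformly. By hypothesis 3 the polynomials are bounded. Thus $u_n\to U$ along a further subsequence, and (3) holds.

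The one-sided constraints pass directly to the limit. In the two-sided case $|U|\le1$, and for continuous compactly supported $\varphi\ge0$,

$$\int\varphi\,d|\mu|\le\liminf\int\varphi\,d|\mu_n|=\lim\int\varphi u_n\,d\mu_n=\int\varphi U\,d\mu.$$

Hence $U\mu=|\mu|$. ∎

Define the *contact set* $S$ to be $\{|U|=1\}$ in $P_a$ and $\{U=0\}$ in $P_\infty$. It is closed and contains the support of $\mu$.

**Lemma 14.** *For almost every Brownian path, every solution has these properties: $Z$ is not a polynomial of degree at most $r$ on any half-line, and $S$ has Lebesgue measure zero. In particular, the support of $\mu$ is unbounded in both directions.*

*Proof.* Fix a smooth $\varphi\ne0$ supported in $(1,2)$ and orthogonal to polynomials of degree at most $r$. If $Z$ is such a polynomial on a right half-line, (3) gives

$$\int\varphi(x/R)\,dW(x)=O(R^{2-r})=O(1).$$

Along $R=2^j$, these integrals are independent centered Gaussians with variances tending to infinity. They are almost surely unbounded. Left half-lines are treated in the same way.

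Next, (3) shows that $U\in C^{r-1}$. The derivative of a $C^1$ function vanishes almost everywhere on each level set. By induction, $U^{(r-1)}=0$ almost everywhere on $S$. If $S$ has positive measure, (3) therefore makes $W$ agree with a $C^1$ function on a set of positive measure.

At almost every point $x$ of that set there is then an integer $K$ such that

$$\frac1b\,\mathrm{Leb}\{0<s<b:|W(x+s)-W(x)|\le Ks\}\to1\quad\text{as }b\downarrow0.$$

For fixed $x$ and $K$ this event has probability zero, because the expectation of the left side tends to zero. Fubini's theorem completes the proof. ∎

## 7. Proofs of Theorems 3–5

We first verify the hypotheses of Lemma 13 in each model, and then draw the conclusions together.

We use Skorokhod's representation in the usual way. Along a further subsequence of any subsequence, we may take copies of the data for which the noise processes converge locally uniformly almost surely, the relevant $o_P(1)$ quantities tend to zero, and the relevant tight quantities stay bounded.

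### 7.1 Rescaling the regression problem

For a length $h$ with $h\to\infty$ and $h=o(n)$, and an amplitude $v>0$, put $x=(j-i)/h$ and

$$e_n(x)=\frac{\hat\theta_j-\theta_j^*}v,\quad u_n(x)=\frac{u_j}{vh^r},\quad q_n(x)=\frac{h^r(D\theta^*)_j}v,\quad W_n(x)=\frac{\sum_{l\le j}\varepsilon_l-\sum_{l\le i}\varepsilon_l}{vh}.$$

The identity $y-\hat\theta=D^\top u$ becomes (14), with $\delta=1/h$ and $w=1$. Uniformly over any range $|j-i|=o(n)$,

$$q_n=(h/n)^r\,(d_0+o(1))/v.$$

If $v=\sigma/\sqrt h$, Donsker's theorem gives $W_n\Rightarrow W$. Since $\gamma>1/2$, Kolmogorov's maximal inequality on dyadic ranges also gives

$$\sup_x\frac{|W_n(x)|}{(1+|x|)^\gamma}=O_P(1). \tag{18}$$

If $vh^r=\lambda$, trend filtering gives a two-sided system. In that case hypothesis 3 of Lemma 13 is automatic, and hypothesis 2 holds whenever $W_n$ and $q_n$ are locally uniformly bounded.

To see this, let $p$ be the Newton polynomial of $\theta^*$ at $i$, of degree $r-1$. For each fixed $R$, we have $|\theta^*-p|=O(v)$ on $I(i,Rh)$, and

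$$N(y-p;I(i,Rh))=O(vh)=O(\lambda h^{1-r}).$$

By (13), $|\hat\theta-p|=O(v)$ on all such windows. Lemma 8 then gives $\|D\hat\theta\|_1=O(vh^{1-r})$ on them. After rescaling, this is hypothesis 2.

### 7.2 The setting of Theorem 4(a)

Take the stated $h$ and $v=\sigma/\sqrt h$. Then $vh^r=\lambda$ and $q_n\to a$. Lemma 13 applies with limit problem $P_a$.

### 7.3 The setting of Theorem 4(b)

Let $h$ be as stated and $v=\sigma/\sqrt h=d_0(h/n)^r$. We first rescale at a coarser scale, defined by

$$v_1=d_0(h_1/n)^r,\qquad v_1h_1^r=\lambda.$$

The assumptions on $\lambda$ give $h_1=o(n)$ and $L:=h_1/h\to\infty$.

At this scale the system is two-sided and $q_n\to1$. Also $W_n\to0$ locally uniformly in probability, because $v_1\sqrt{h_1}\to\infty$. Problem $P_1$ with $W=0$ has the solution $(Z,U)=(0,1)$, which is unique by Lemma 12. Lemma 13 therefore shows that, with probability tending to one, $u_j>0$ on $I(i,6h_1)$. It also gives

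$$\max_{I(i,6h_1)}|\hat\theta-\theta^*|=o_P(v_1).$$

By (8), $u_j>0$ implies $(D\hat\theta)_j\ge0$.

Now rescale with $(h,v)$, using $u_j-\lambda$ in place of $u_j$. Subtracting a constant does not affect (14). With probability tending to one we obtain a one-sided system on $[-5L,5L]$, with $q_n\to1$. Since $v_1/v=L^r$, it satisfies $\int e_n^2=o_P(L^{2r+1})$.

By (18) and Lemma 11, Lemma 13 applies with limit problem $P_\infty$.

### 7.4 The setting of Theorem 5(a)

The optimality conditions are $y-\hat\theta=D^\top u$, $u\le0$, $D\hat\theta\ge0$ and $u_j(D\hat\theta)_j=0$. Rescale with $(h,v)$ as in Section 7.3. This gives a one-sided system on $[-5L,5L]$, where $L=bn/h$ for a small fixed $b>0$. To apply Lemmas 11 and 13, it remains to show that $e=\hat\theta-\theta^*$ satisfies $\|e\|_2^2=o_P(n)$.

Since $\theta^*$ is feasible, $\|e\|_2^2\le\langle\varepsilon,e\rangle$. In particular $\|e\|_2\le\|\varepsilon\|_2=O_P(\sqrt n)$.

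Fix $0<\vartheta<1/2$. Because $De\ge-Cn^{-r}$, (6) and (4) give $|e|=O_P(1)$ and $|\Delta e|=O_P(1/n)$, uniformly on $[\vartheta n,(1-\vartheta)n]$. By summation by parts, this range contributes $O_P(\sqrt n)$ to $\langle\varepsilon,e\rangle$. By Cauchy–Schwarz, the remaining indices contribute at most $(\sigma^2\sqrt{2\vartheta}+o_P(1))n$. Letting $\vartheta\downarrow0$ proves the claim.

### 7.5 The setting of Theorem 5(b)

We use the following unconditional results of Balabdaoui and Wellner ([13]; see also [12, (2.4) and (2.6)]).

- Both estimators exist and are splines of degree $r-1$.
- They converge to $g_0$ almost surely, uniformly on compact subsets of $(0,\infty)$.
- Put $w=1$ for the LSE and $w=g_0(x_0)/\hat g$ for the MLE. Wherever $\hat g(y)>0$, the function
$$F(y)=\int_0^y\frac{(y-s)^{r-1}}{(r-1)!}\,w(s)\big(d\mathbb G_n(s)-\hat g(s)\,ds\big)$$
satisfies $F(y)\le0$, with equality at the knots of $\hat g$.

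Let $G_0$ be the distribution function of $g_0$, and put $v=d_0h^r=\sqrt{g_0(x_0)/(nh)}$. With $y=x_0-hx$, define

$$e_n(x)=\frac{\hat g(y)-g_0(y)}v,\qquad u_n(x)=\frac{F(y)}{vh^r},\qquad q_n(x)=\frac{(-1)^rg_0^{(r)}(y)}{d_0},$$

$$w_n(x)=w(y),\qquad W_n(x)=\frac1{vh}\int_y^{x_0}w\,d(\mathbb G_n-G_0).$$

Differentiating $F$ shows that these satisfy (14) with $\delta=0$. Also $\mu_n\ge0$, because $\hat g$ is $r$-monotone.

Take $L=b/h$ for a small fixed $b>0$. Note that $g_0(x_0)>0$, since $d_0>0$. By consistency, the system is one-sided on $[-5L,5L]$ with probability tending to one, and $\int e_n^2=o_P(L^{2r+1})$. Moreover $q_n,w_n\to1$ locally uniformly.

Let $W_n^0$ be defined like $W_n$ with $w=1$. This is the usual local empirical process. It converges weakly to Brownian motion, and Doob's inequality gives $\mathbb E\sup_{|x|\le R}|W_n^0(x)|^2=O(R)$ for $R\le5L$. Hence it satisfies (18) on $[-5L,5L]$.

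Since $w_n$ is monotone, integration by parts gives

$$\sup_{|x|\le R}|W_n-W_n^0|\le C\sup_{|x|\le R}|w_n-1|\ \sup_{|x|\le R}|W_n^0|.$$

So $W_n$ also converges to Brownian motion and satisfies (18). Lemmas 11 and 13 apply with limit problem $P_\infty$.

### 7.6 Conclusion

**Theorem 3.** Every real $a$ occurs in Section 7.2: take $f(x)=ax^r/r!$, $\sigma=1$ and $\lambda=\lambda_*$. Problem $P_\infty$ occurs in Section 7.3. Lemma 13 therefore gives existence for almost every Brownian path. Lemmas 12 and 14 give uniqueness of $(Z,U)$.

The solving triples $(W,Z,U)$ form a Borel subset of $C(\mathbb R)^3$, so the unique solution is a measurable function of $W$. Translating it by $s$ gives the solution for $W(s+\cdot)-W(s)$. Hence $(Z,U)$ is stationary.

The contact set has measure zero, so stationarity gives $\mathbb P(0\in S)=0$. Thus $\mu$ vanishes near $0$, and $Z$ is a polynomial there. If some $Z^{(j)}(0)$ with $j<r$ were almost surely constant, stationarity would make $Z$ a polynomial of degree at most $j$ on $\mathbb R$. This contradicts Lemma 14.

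**Theorems 4 and 5.** In every model above, Lemma 13 and uniqueness give $(e_n,u_n)\to(Z,U)$ locally uniformly and $\mu_n\to\mu$ vaguely, almost surely on the representation space.

Since $0\notin S$, there is a neighborhood of $0$ on which $\mu_n=0$ for all large $n$. So no knot approaches $0$. On that neighborhood $\partial^re_n=-q_n$ is bounded. By (4) and the Arzelà–Ascoli theorem,

$$\partial^je_n(0)\to Z^{(j)}(0),\qquad0\le j<r.$$

These are the vectors in Theorems 4 and 5.

Finally, by Lemma 14, for each $m$ there are $m$ disjoint bounded open intervals on each side of $0$ that meet the support of $\mu$. By vague convergence, each contains a knot for all large $n$. The $m$th knot on either side therefore stays at bounded rescaled distance.

Every subsequence has a further subsequence along which these conclusions hold, with the same limit law. They therefore hold along the full sequence. ∎
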